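# Weak columnar disorder turns the first order transition of the Potts model into a McCoy–Wu transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Potts (random-cluster) model with columnar disorder of self-dual law. For large $q$ the homogeneous model has a first order transition. We prove that disorder of any strength $0<\sigma\le c\log q$, however weak, makes the free energy infinitely differentiable. We also identify the critical behavior that replaces phase coexistence. At the self-dual point the logarithm of the correlation length of a strip of width $L$ is of order $\sqrt L$, the critical window has width $L^{-1/2}$, and the limit law is the Brownian one predicted for the Ising model. The proof joins a contour analysis at the Imry–Ma scale to a rigorous strong disorder renormalization.

*AMS subject classification:* 82B44, 82B27, 60K35, 60K37.

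## 1. Introduction

McCoy and Wu [19] predicted that disorder which is constant along one lattice direction changes Onsager's transition into a transition of infinite order. Their analysis rests on a formula for the free energy in terms of products of $2\times2$ random matrices. Comets, Giacomin and Greenblatt [6] proved the prediction in the continuum approximation of those products.

Fisher [9] explained the phenomenon through the strong disorder renormalization of Ma, Dasgupta and Hu [18]. His explanation does not use the exact solution, and it suggests that the McCoy–Wu transition is universal. The Potts model is the natural test.

- At strong disorder, Senthil and Majumdar [21] argued that its critical behavior does not depend on the number of states $q$.
- For $q>4$ the homogeneous transition is of first order [8, 16]. Weak disorder is expected to round it [14] and to lead to the same critical point. Numerical evidence for a single universality class is given in [4].

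The rounding theorems of Aizenman and Wehr [2] and of Greenblatt, Aizenman and Lebowitz [12] give continuity of a first derivative of the free energy. For a recent quantitative result with independent bonds, see [23]. These results do not identify the rounded transition. Here we identify it, for columnar disorder and large $q$.

### 1.1. The model

Put $n=\sqrt q$. A point $(i,t)\in\mathbb Z^2$ is a *site* if $i+t$ is even and a *vertex* otherwise. We call $\{i\}\times\mathbb Z$ *line* $i$, and $t$ *time*.

A configuration marks some sites. An unmarked site $(i,t)$ joins the vertices $(i,t\pm1)$, and a marked site joins $(i\pm1,t)$. The even lines then carry a bond configuration on a square lattice, and the odd lines carry its dual.

Draw the two vertical sides of the unit square around each unmarked site, and the two horizontal sides around each marked site. This gives the loops that separate even clusters from odd clusters. The weight of a configuration is
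$$
n^{\#\text{loops}}\prod_i a_i^{\#\text{marks on line }i},\qquad a_i=\exp\big(-\sigma\omega_i-(-1)^i\delta\big). \tag{1.1}
$$
The $\omega_i$ are IID, with variance one and a density $\nu\in C_c^\infty(\mathbb R)$.

For either parity, (1.1) is a random-cluster measure with cluster weight $q$. For integer $q$ it represents the Potts model on the even vertices, with $e^{\text{coupling}}-1$ equal to $\sqrt q\,e^{\delta-\sigma\omega_i}$ on horizontal edges and to $\sqrt q\,e^{\delta+\sigma\omega_i}$ on vertical edges. Thus $\delta$ plays the role of the inverse temperature. Translation by $(1,1)$ shows that the model is self-dual in law at $\delta=0$.

### 1.2. The order of the transition

Let $f[i,j]$ be the logarithm of the partition function per unit time when marks are allowed only on lines $i,\dots,j$. Set
$$F(\delta)=\lim_{L\to\infty}L^{-1}\mathbb E f[1,L].$$
Up to normalization and an affine term, this is the quenched Potts free energy. For $\sigma=0$ and $q>4$, its derivative jumps at $\delta=0$.

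**Theorem 1.1.** *There are $q_0$ and $c_0>0$, depending only on $\nu$, such that $F\in C^\infty(\mathbb R)$ whenever $q\ge q_0$ and $0<\sigma\le c_0\log q$.*

This covers arbitrarily weak disorder at fixed $q\geq q_0$. It also covers any fixed disorder strength once $q$ is large.

### 1.3. The critical behavior

A *chain* is an interval of lines $J=[i,j]$ with $j-i$ even. Its parity is that of $i$. A *spine* of $J\times[0,T]$ is a path of this parity, inside the box, from the bottom to the top. With free boundary conditions for that parity, define
$$1/\xi(J)=-\lim_{T\to\infty}T^{-1}\log\phi(\text{spine}).$$
For even $J$ and integer $q$, $\xi(J)$ is the correlation length of the Potts spins along the strip.

**Theorem 1.2.** *Under the same assumptions there are $\alpha,\beta>0$ with the following property. For every $\theta\in\mathbb R$, if $\delta=\theta/\sqrt L$ and $L\to\infty$ through even integers, then*
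$$
\frac{\log\xi([0,L])}{\sqrt L}\ \Longrightarrow\ \max_{0\le s\le t\le1}\big\{\alpha(B_t-B_s)+\beta\theta(t-s)\big\},
$$
*where $B$ is a standard Brownian motion. Moreover $\alpha\sim(\log q)^2/(4\sqrt6\,\sigma)$ when $q\to\infty$ and $\sigma/\log q\to0$.*

These are Fisher's exponents, $\psi=1/2$ for activated scaling and $2$ for the correlation length. By monotonicity, the ratio tends in probability to $\infty$ for fixed $\delta>0$ and to $0$ for fixed $\delta<0$. So there is a transition at $\delta=0$, although $F$ is smooth there.

We do not prove that $F$ is non-analytic. We also do not treat $q<q_0$, or disorder whose law is not self-dual.

### 1.4. Heuristic arguments and idea of the proof

Weak disorder acts as a random field that chooses between the two coexisting phases [3, 14]. The lines therefore split into ordered and disordered domains, as in the random field Ising chain [5, 10]. Domains have random lengths of order $(\log n/\sigma)^2$, and crossing one has a probability exponentially small in its length. At the scale of domains the model is thus strongly disordered. The weaker the original disorder, the stronger the effective one.

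We then renormalize. The difficulty is that errors made at one scale add up linearly, while the effective random potential grows only like a square root. We overcome this by measuring the effective couplings again at each scale, in a way that is almost insensitive to boundary conditions.

The contour step follows Pirogov–Sinai theory [16], with the duality shift of the interior of a loop found in [7]. The treatment of rare bad regions follows the multiscale scheme of Fröhlich and Spencer [11].

## 2. Crossings and effective heights

Until Section 6 we take $\delta=0$. Let $\lambda$ be the even integer nearest to $(\log n/\sigma)^2$, and put $\mu=\lambda\log n$. Our assumptions say that $n$ and $\lambda$ are large. In particular $|\log a_i|\le\log n$. Constants $C,c$ depend at most on $\nu$, and we ignore the rounding of times.

We use the domain Markov property, the FKG inequality and the comparison of boundary conditions [13]. We also use finite energy: the conditional odds of a mark on line $i$ lie in $[a_i/n,na_i]$. A bound in a box is *uniform* if it holds for all boundary conditions.

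Let $J=[i,j]$ be a chain and $J^\circ=[i+1,j-1]$. A *crossing* of $J$ is a path of the opposite parity from line $i-1$ to line $j+1$. In a given time window there is either a crossing or a spine, and not both. A *span* of $J$ is a path of its own parity from line $i$ to line $j$, that is, a crossing of $J^\circ$. Every spine meets every span.

For $T=e^w$, let $p^+(J,w)$ and $p^-(J,w)$ be the largest and smallest probabilities that $J\times[0,T]$ is crossed, over boundary conditions on $J\times[-T,2T]$. For $u,v\ge0$, let $uJv$ be the chain obtained by adding a line at each end of $J$, with weights $ne^{-u}$ and $ne^{-v}$.

**Lemma 2.1.** (i) *We have*
$$\tfrac12\min\big(1,e^{w-u-v}n^{-C|J|}\big)\le p^\pm(uJv,w)\le e^{w-u-v}n^{C|J|}.$$

(ii) *Let $u\ge w+4\log n$, and fix a boundary condition. Let $\phi_0$ be the measure conditioned on having no marks on the left added line. Then the crossing probability is within a factor $n^C$ of*
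$$e^{-u}\sum_t\phi_0(\text{marking that line at time }t\text{ creates a crossing}).$$

*Proof.* For the lower bound in (i), try a straight crossing at each time. For the upper bound, a crossing needs marks on the added lines at some times $t,t'$, with no straight blocking path across $J$ in between. Such a path appears at every second time with conditional probability at least $n^{-C|J|}$. Sum over $t,t'$.

For (ii), each mark on the added line multiplies the weight by a factor in $[e^{-u},n^2e^{-u}]$, and a crossing needs only one of these marks. ∎

### 2.1. Height systems

A *height system* is a sequence $x_i\ge0$. Its *potential* $V$ is the function on half-integers with increment $(-1)^ix_i$ across line $i$. Put
$$
H([i,j])=x_i-x_{i+1}+\dots+x_j,\qquad K_w(J)=\max\sum_r\big(H(J_r)-w\big).
$$
The maximum is over families, possibly empty, of disjoint subchains of $J$ with the parity of $J$. In $uJv$ the added lines have heights $u$ and $v$.

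**Definition 2.2.** The system is $(\Gamma,\Delta)$-*accurate* for $J$ if, for all $u,v\ge0$ and $w\in[\Gamma,\Gamma^3]$,
$$
p^+(uJv,w)\le\exp\big(w-H(uJv)+\Delta\big),\tag{U}
$$
$$
p^-(uJv,w)\ge\exp\big(-K_{w-\Delta}(uJv)-\Delta\big).\tag{L}
$$

We always have $\log n\le\Delta\ll\Gamma$ and $x_i\le C\Delta$. Four properties will be used repeatedly.

1. By Lemma 2.1(ii)*,* it suffices to check $u,v\le2w$, at the cost of adding $C\log n$ to $\Delta$.
2. Accuracy for $J^\circ$ gives (U) and (L) for $J$ itself, with error $C\Delta$.
3. A change of system that moves every alternating sum by at most $\Delta'$ adds at most $\Delta'$ to the error.
4. *Uniqueness.* Take $w\ge2\Delta+\sum_Jx_i$ and $u=v=2w$. Then (U) and (L) give
$$H(J)=\log p^+(uJv,w)+3w+O(\Delta).\tag{2.1}$$

By (2.1), two accurate systems have the same increments up to $C\Delta$, provided some such $w$ is admissible for both. By Lemma 2.1(i) we also get $|H(J)|\le C|J|\log n+C\Delta$.

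A *skeleton at level $h$* of a function on an interval is a sequence of *corners* $z_0<\dots<z_m$ with the following properties.

- On the *slopes* $[z_{k-1},z_k]$ the function moves alternately up and down, by at least $h$.
- On each slope it attains its extrema at the ends, and makes no move of size $h$ in the opposite direction.
- On each of the two end pieces it oscillates by less than $h$, and the adjacent corner is still an extremum.

To obtain one, maximize first $m$ and then the total variation along the corners. The notion is local: a corner flanked by two slopes can be kept when the function is changed outside them. For a potential, slopes can be taken to be chains, and $K_h$ is the sum of $H-h$ over the slopes of the relevant parity.

### 2.2. Good windows

A *scale* $\ell$ is a power of two. A *window* of scale $\ell$ is an interval of $\lambda\ell$ lines. With $\eta=10^{-3}$, set
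$$\Gamma_\ell=\mu\ell^{1/2-\eta},\qquad\Delta_\ell=\mu\ell^{1/4}.$$

A window $Q$ is *good* if it has a *witness*. This is a system with $x_i\le\Delta_\ell$ which is $(\Gamma_\ell,\Delta_\ell)$-accurate for all chains in $Q$, and whose potential satisfies:

- **(G1)** every interval of $\lambda\ell^{1-\eta}$ lines contains a rise and a fall of size at least $5\Gamma_\ell$;
- **(G2)** on every interval of $\lambda\ell^{1-3\eta}$ lines the oscillation is at most $\Gamma_\ell/2$.

For good $Q$, let $S(Q)$ be the midpoint of the range of the total increment $V(Q)$ over all witnesses. For bad $Q$ put $S(Q)=0$. The conditions on witnesses are closed, so $S(Q)$ is measurable. It depends only on the disorder in $Q$. Its law is symmetric, because reflecting $Q$ exchanges the parities. By (G2), $|S(Q)|\le\mu\ell^{1/2+2\eta}$.

Uniqueness shows that $S(Q)$ is within $C\Delta_\ell$ of the increment of any witness. More generally, we will compare systems of scales $\ell\le\ell'\le\ell^{1.06}$ on at most $3\lambda\ell$ lines. Then $w=\mu^2\ell^{1.3}$ is admissible in (2.1) for both.

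**Theorem 2.3.** *For every sufficiently large scale $\ell_*$ there is $n_0$ such that the following holds for $n,\lambda\ge n_0$ and all scales $\ell\ge\ell_*$. A window $Q$ of scale $\ell$ is bad with probability at most $\ell^{-40}$. Moreover $\|S(Q)\|_2/(\mu\sqrt\ell)$ differs from $6^{-1/2}$ by an amount that tends to zero as $\ell_*\to\infty$.*

## 3. Comparison with independent percolation

Split a chain $J$ into $N$ consecutive chains. Call those of one parity *wires* and the others *barriers*. Paths with the parity of the wires are *open*, and the other paths are *closed*.

Divide time into blocks of length $\tau$. Let $d\ge0$, $\varepsilon>0$ and $g\ge20(d+\log10N)$. Give each piece a number $y\ge\log\tau+g$, and assume the following bounds, all uniform.

- **(W1)** Each wire $A$ satisfies $p^+(A,\log2\tau)\le\tau e^{-y+d}$.
- **(W2)** Each wire $A$ lies in a strip $A^+\subset J$ with two properties. In each block, except with probability $\varepsilon$, the configuration in $A^+$ designates a span of $A$. Spans designated in consecutive blocks are joined by an open path in $A^+$ within these two blocks, except on an event $X$. This event depends only on that box, and has probability at most $\tau e^{-y}$ uniformly in the box extended by two blocks at each end.
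- **(B)** For each barrier, in any 20 consecutive blocks, with probability at least $\tau e^{-y}$ some open path crosses the barrier and spans the adjacent wires.

If $d=0$ we may take $A^+=A$, and then (W2) only asks that spans exist.

Let $\hat J$ be the $N$-line chain with heights $y$, and put $\Delta_1=C\big(N^2+\log(2+\sum y)\big)$.

**Lemma 3.1.** *Let $w\ge\max(\log\tau+g,\Delta_1)$. If the end pieces are wires, then*
$$p^+(J,w)\le\exp\big(w-H(\hat J)+\Delta_1\big)+CNe^w\varepsilon.$$
*If they are barriers, then*
$$p^-(J,w)\ge\exp\big(-K_{w-\Delta_1}(\hat J)-\Delta_1\big)-CNe^w\varepsilon.$$

*Proof.* Group the blocks into slabs of $m=\lceil e^{g/2}\rceil$ blocks. We may assume $\varepsilon\le c/(mN)$, since otherwise the claims are trivial.

The *node* of a wire in a slab is its lowest span above the bottom of the slab. At step $k$ we reveal everything below slab $k$, and each wire up to its node. The unexplored part has a random-cluster law. Inside a wire, it is at least as favorable to open paths as the restriction of the free measure in any rectangle, because the node is open. So (W1) also bounds closed crossings just above a node.

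Call a slab *irregular* if a designated span is missing in one of its blocks $2,\dots,m$, or if a next node does not lie in block $m+1$. We stop at the first irregular slab and grant all connections from then on. This accounts for the terms $CNe^w\varepsilon$. The following estimates are conditional on step $k$.

*Failures.* A wire *fails* if its two successive nodes are not joined in the newly revealed region. For a set $\mathcal U$ of wires we claim
$$
\phi(\text{slab regular, all wires of }\mathcal U\text{ fail})\le2\prod_{\mathcal U}m\tau e^{-y}.\tag{3.1}
$$
Consider the sequence formed by the node, the designated spans and the next node. For a failing wire, two consecutive terms are not joined. This selects one of $m$ pairs of blocks. The wire is crossed in that pair. If the pair is not the first or the last, $X$ occurs there too.

Fix the selected pair for every wire of $\mathcal U$. Call a wire *isolated* if its pair is more than six blocks from the other selected pairs and from the ends of the slab. Use (W2) for isolated wires and (W1) for the others. The boxes involved are disjoint, so the bounds multiply.

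It remains to average $e^{d\cdot\#\text{non-isolated}}$ over independent uniform choices of the pairs. Choose them one at a time. Each falls within six blocks of an end or of an earlier choice with probability at most $13(N+2)/m$. The non-isolated wires number at most three times these collisions. So the average is at most $(1+13e^{3d}(N+2)/m)^N\le2$, which proves (3.1).

*Bridges.* By (W1) and the existence of spans, with probability at least $1/2$ every wire has an open path from its node to the top of block $m+1$. By (B), a given barrier has its open path somewhere in blocks $3,\dots,m$ with probability at least $m\tau e^{-y}/100$. These events are increasing. By FKG, for any set $\mathcal U$ of barriers,
$$
\phi(\text{no failure and all of }\mathcal U\text{ bridged, or slab irregular})\ge\tfrac12\prod_{\mathcal U}\frac{m\tau e^{-y}}{100}.\tag{3.2}
$$

*Domination.* The slab induces a partition $\pi$ of the old and new nodes. If the end pieces are barriers, we add the two boundary lines as nodes that never fail.

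Let $\pi'$ be the corresponding partition for independent continuous-time percolation run for time $m\tau$. In it, wires are cut at rates $\Lambda e^{-y}$ and barriers are bridged at rates $e^{-y}/\Lambda$, where $\Lambda=1000N$. In this model nothing happens in the slab with probability at least $1/2$.

We show that $\pi$ dominates $\pi'$. Let $E$ be an increasing set of partitions, and let $\pi_0$ be the partition with no failure and no bridge.

Suppose $\pi_0\in E$. Sum (3.1) over the sets $\mathcal U$ whose failure takes $\pi_0$ out of $E$. Each term is at most the probability that, in the independent model, exactly the wires of $\mathcal U$ are cut and nothing is bridged. Hence $\mathbb P(\pi\notin E)\le\mathbb P(\pi'\notin E)$.

Suppose $\pi_0\notin E$. Let $\mathcal U$ range over the sets of bridges that take $\pi_0$ into $E$. Since $\sum_{\mathcal U\neq\emptyset}N^{-|\mathcal U|}\le2$,
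$$
\mathbb P(\pi'\in E)\le\sum_{\mathcal U}\prod_{\mathcal U}\frac{m\tau e^{-y}}\Lambda\le2\max_{\mathcal U}\prod_{\mathcal U}\frac{m\tau e^{-y}}{1000}.
$$
By (3.2) this is at most $\mathbb P(\pi\in E)$.

Applying this slab after slab, open paths of the independent model lift to open paths of ours. For the first claim, use slabs covering $[0,e^w]$ with a margin, and lift a spine. For the second, use slabs inside $[0,e^w]$, and lift a crossing. Lemma A.1 completes the proof, because the factors $\Lambda$ change the heights by $N\log\Lambda$ in total. ∎

## 4. The Imry–Ma scale: first part of the proof of Theorem 2.3

In this section $\ell$ is fixed, and $o(\cdot)$ refers to $n,\lambda\to\infty$. Put $\vartheta=\frac14\log n$.

The total length of the loops in a box is fixed. So (1.1) is proportional to $\prod_\gamma n^{1-|\gamma|/4}\prod_ia_i^{\#\text{marks}}$.

Call a loop *large* if its diameter is at least $b=\lambda^{1/4}$. The large loops divide the box into regions. In each region, the vertices adjacent to large loops have a common parity, the *phase* of the region. Adjacent regions have opposite phases. A path of diameter at least $b$ lies in regions whose phase is its parity.

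### 4.1. Summing out the small loops

For a set $D$ of vertices of one parity, let $Z(D)$ be the free random-cluster partition function on $D$. We normalize it so that the empty configuration has weight one.

Let $\gamma$ be the outer loop of a nontrivial cluster, so $|\gamma|\ge8$. Let $D$ be the set of vertices of that parity inside $\gamma$, and $\partial\subset D$ the set of those adjacent to $\gamma$. Let $Z_\gamma$ be the weight of the configurations on $D$ that contain $\gamma$, and put
$$z(\gamma)=Z_\gamma/Z(D\setminus\partial).$$
Expand in external loops and iterate inside the sets $D\setminus\partial$. The partition function of a region, given the large loops, becomes that of a polymer gas. The polymers are the small loops, with weights $z(\gamma)$, and they are compatible when their sets $\partial$ are disjoint.

Suppose first that $\sigma=0$. Then $Z_\gamma=n^{1-|\gamma|/4}Z(D^*)$, where $D^*$ is the set of vertices of the other parity inside $\gamma$. Since $D^*+(1,1)\subset D$, we get
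$$Z_\gamma\le n^{1-|\gamma|/4}Z(D).$$
It follows that, under any free measure on a set without holes, $\gamma$ is an external loop with probability at most $n^{1-|\gamma|/4}$. Summing over loops, each vertex is isolated with probability at least $1/2$. By FKG, $Z(D\setminus\partial)\ge2^{-|\gamma|}Z(D)$. Hence $z(\gamma)\le2^{|\gamma|}n^{-|\gamma|/8}$.

The disorder changes $\log z(\gamma)$ by at most $C\sigma|D|\le C\sigma b|\gamma|=o(\vartheta)|\gamma|$. So for all small loops,
$$
z(\gamma)\le n^{-|\gamma|/10},\qquad|\partial\log z(\gamma)/\partial\omega_k|\le C\sigma|\gamma|^2.
$$

For large $n$ the Kotecký–Preiss theorem [15] applies. The logarithm of the partition function is a sum of cluster terms $\Phi$, each a monomial in the weights, and $\sum|\Phi|\,n^{\text{size}/20}\le1$ over the clusters through any vertex. Share each term equally among the vertices it covers. The logarithm is then a sum of contributions $\varphi_i$, one for each polymer vertex on line $i$, up to $C$ times the boundary length.

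By self-duality, $\varphi_i$ is the same function of $(\omega_{i+k})_k$ for both parities. It satisfies
$$
|\varphi_i|\le1,\qquad\sum_i\sup|\partial\varphi_i/\partial\omega_k|\le\sigma n^{-1/20}.\tag{4.1}
$$

### 4.2. The random field and its domains

Let $G$ have increment $\frac12(-1)^i(\sigma\omega_i-\varphi_i)$ across line $i$. This is the gain, per unit time, of the even phase over the odd phase.

The $\varphi_i$ have a common mean. By (4.1) and the bounded differences inequality, the centered sum of $(-1)^i\varphi_i$ over $k$ consecutive lines is sub-Gaussian with variance at most $Ck\sigma^2n^{-1/10}$. By chaining, these sums are uniformly $o(\vartheta)$ on intervals of length $O(\lambda)$, in probability. Hence $G(\lambda\,\cdot)/(2\vartheta)$ converges to a two-sided standard Brownian motion.

Call *domains* the slopes of the skeleton of $G$ at level $2\vartheta$ on $\mathbb Z$. Moving corners by one line if necessary, rising domains are even chains and falling domains are odd chains.

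In the Brownian limit the slopes are IID, up to sign [20]. Their height is $1+\zeta$, with $\zeta$ standard exponential. Their length $l$ satisfies
$$
\mathbb E[e^{-sl}\mid\zeta]=\frac{\sqrt{2s}}{\sinh\sqrt{2s}}\,e^{-\zeta(\sqrt{2s}\coth\sqrt{2s}-1)}.
$$
So $l$ has exponential moments, and
$$
\mathbb El=1,\qquad\operatorname{Var}l=\operatorname{Cov}(l,\zeta)=\tfrac23.\tag{4.2}
$$

Define $x_i=\log n$ if $i$ has the parity of its domain, and $x_i=0$ otherwise. A domain $J$ then has height $H(J)=2\vartheta(|J|+1)$.

**Proposition 4.1.** *For every large fixed $\ell$, and for $n,\lambda$ large enough, this system is a witness for a given window of scale $\ell$ with probability at least $1-\ell^{-40}$.*

*Proof.* The rescaled potential $V(\lambda\,\cdot)/\mu$ converges to a function with derivative $\pm\frac12$, whose sign alternates along the Brownian slopes. Standard estimates for sums of IID lengths give, with probability at least $1-\ell^{-41}$, both (G1) and (G2), and that all domains meeting the window have at most $\lambda\ell^{1/10}$ lines.

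Almost surely, Brownian slopes have height strictly above one, counter-moves strictly below one, and unique extrema. We discard a further event of arbitrarily small probability and choose constants in the following order.

1. Choose $N$ and $\epsilon_0$ so that fewer than $N/2$ domains meet the window, each with at least $\epsilon_0\lambda$ lines.
2. Choose $\epsilon\ll\min(\epsilon_0,1/N)$.
3. Choose $\kappa>0$ so that each domain has $G$-height at least $(2+2\kappa)\vartheta$ and counter-moves at most $(2-2\kappa)\vartheta$. Require also that $G$ stays $2\kappa\vartheta$ away from each extreme value, at distance more than $\epsilon\lambda$ from the corresponding end.

Fix a domain $J$, say an even one. Let $J'$ be $J$ shortened by $\epsilon\lambda$ at both ends. Let $M=10\ell/\kappa$. Let $\mathcal A$ be the event that some odd path in $J'\times[0,M\lambda]$ either crosses $J'$ or has duration at least $M\lambda/2$. We claim that, uniformly in the box $J\times[-M\lambda,2M\lambda]$,
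$$
\phi(\mathcal A)\le\exp\big(-H(J)+C\epsilon\mu\big).\tag{4.3}
$$

The worst boundary condition is the one that is free for even paths, so the exterior has the odd phase. By Section 4.1, a family $\mathcal G$ of large loops with total length $|\mathcal G|$ has logarithmic weight
$$\text{const}-\mathcal E(\mathcal G)+o(\vartheta)|\mathcal G|+o(\mu),$$
where
$$
\mathcal E(\mathcal G)=\vartheta\cdot(\text{horizontal length of }\mathcal G)+\sum_{\text{rows}}\ \sum_{[z,z']}\big(2\vartheta-G(z')+G(z)\big).
$$
The inner sum is over the even-phase intervals of the row.

By the choice of $\kappa$, the contribution of a row is minimal, up to $o(\vartheta)$, when the whole row is even. It exceeds that value by at least $\kappa\vartheta$ unless the row is even throughout $J'$. Call a row *bad* in the first case and *good* in the second, that is, good when it is even throughout $J'$. The same conclusions hold with $\vartheta$ replaced by $(1-o(1))\vartheta$.

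Compare with the family consisting of one loop along the boundary of the box. Its horizontal length is $2|J|$, and all its rows are entirely even. There are two cases on $\mathcal A$.

- If at least $M\lambda/2$ rows are bad, the excess energy is at least $\kappa\vartheta M\lambda/2-2\vartheta|J|-o(\mu)\ge H(J)$.
- Otherwise there are good rows below time $0$ and above time $M\lambda$, and the odd path must cross $J'$. Along every line of $J'$ the phase then reads odd, even, odd, even, odd. So the horizontal length is at least $4|J'|$, and the excess is at least $H(J)-C\epsilon\mu$.

To sum over $\mathcal G$, give up a fraction $(\log n)^{-1/2}$ of $\vartheta$. Since large loops have length at least $b$,
$$\sum_{\mathcal G}e^{-\vartheta|\mathcal G|/\sqrt{\log n}}\le2.$$
This proves (4.3).

We now check the hypotheses of Lemma 3.1 with $\tau=e^{C_0\epsilon\mu}$, where $C_0$ is large.

A crossing of $J$ implies a time translate of $\mathcal A$. So (W1) holds with $d=0$ and $y=H(J)-C\epsilon\mu$.

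By (4.3), $J'$ is spanned in time $M\lambda$ with probability at least $1/2$. Fix the endpoints by pigeonhole and extend by straight segments. Then, with probability at least $e^{-C\epsilon\mu}$, $J$ has a span starting from any prescribed vertex of an end line. Repeated attempts give (W2) with $\varepsilon=\exp(-e^{\epsilon\mu})$.

A straight crossing of a domain has conditional probability at least $e^{-H(J)-o(\mu)}$. Extending it by spans gives (B) with $y=H(J)+C\epsilon\mu$.

Now consider any $uJv$ in the window, with $u,v\le2w$. If $J$ has at most $10\lambda\ell^{1/10}$ lines, (U) and (L) follow from Lemma 2.1(i). Otherwise take as wires the complete domains of the required parity. For (U), also take as a wire each added line whose height is at least $\mu$, and discard what lies outside the extreme wires.

Only the two outermost barriers may fail to be complete domains. They have $O(\lambda\ell^{1/10})$ lines, so straight paths give them values of $y$ that are correct up to $C\mu\ell^{1/10}$. Lemma 3.1, with $g=\epsilon\mu$, gives (U) and (L) with error
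$$C\mu\ell^{1/10}+CN\epsilon\mu+o(\mu)\le\Delta_\ell.$$
The additive terms in $\varepsilon$ are doubly exponentially small in $\mu$ and can be absorbed. ∎

## 5. Renormalization: the proof of Theorem 2.3

### 5.1. One step

Let $I$ be an interval of lines. Let $\mathcal B\subset I$ be a union of at most six intervals. Lines outside $\mathcal B$ are *clean*.

A system vanishing on $\mathcal B$ is *accurate modulo $\mathcal B$* if (U) and (L) hold after the following penalty. In (L), add $C_1\log n$ to the height of each line of $\mathcal B$ with the parity of $uJv$. In (U), add it to each line of $\mathcal B$ with the other parity. Both changes weaken the bounds. The constant $C_1$ is fixed in Section 5.2.

**Lemma 5.1.** *Let $\ell=2^{\lceil0.95\log_2\ell'\rceil}$ be large, and let $|\mathcal B|\le18\lambda\ell$. Suppose that $x_i\le C\Delta_\ell$, and that $x$ is $(\Gamma_\ell,C\Delta_\ell)$-accurate modulo $\mathcal B$ for all chains with at most $\lambda\ell/8$ clean lines. Suppose that (G1) and (G2) hold on clean intervals, with the weaker constants $4\Gamma_\ell$ and $3\Gamma_\ell/4$.*

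*Then there is a system $x'\le\Delta_{\ell'}$ that is $(\Gamma_{\ell'},\Delta_{\ell'}/2)$-accurate modulo $\mathcal B$ for all chains with at most $\lambda\ell'$ clean lines. On each such chain, $V'-V$ oscillates by at most $\mu\ell^{1/3}$.*

*Proof.* Write $\Gamma=\Gamma_\ell$ and $\Delta=\Delta_\ell$. Put $g=C_2\Delta$, where $C_2$ is much larger than the constants in Steps 2 and 3. Until Step 5 we work in an interval with at most $3\lambda\ell'$ clean lines.

**Step 1: a gap.** By (G2), the skeletons at level $\Gamma$ of the clean components have at most $N=\ell^{0.06}$ slopes in total. The maximal number of slopes decreases with the level, and $gN\ll\Gamma$. So there is $h\in[\Gamma,2\Gamma]$ for which this number is the same at levels $h$ and $h+3g$.

Fix skeletons at level $h+3g$. Their slopes have height at least $h+3g$ and no counter-move of size $h$. Call a slope *inner* if it has two further slopes on each side in its component. Put
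$$\tau=e^{h+g},\qquad\varepsilon=\exp(-e^{g/2}).$$

By (G1), an interval with no rise of size $h$, or with no fall of size $h$, has at most $7\lambda\ell^{1-\eta}$ clean lines. So the accuracy hypothesis applies to any union of a bounded number of such intervals.

**Step 2: local estimates.** Choose an open parity. Let $P$ be the potential that falls across lines of this parity and rises across the others. The rising lines carry the penalty.

Let $A=[i,j]$ be a falling slope of $P$ at level $h$, of height $H$. By (U),
$$
p^+(A,w)\le e^{w-H+C\Delta},\qquad \Gamma\le w\le\Gamma^3.\tag{5.1}
$$
By (L) for $A^\circ$, there is a span of $A$ within time $\tau_0=e^{h+C\Delta}$, with probability at least $e^{-C\Delta}$.

The span can also be started at a prescribed vertex of line $i$, provided $i$ is not an added line. To see this, attach to $[i,j-1]$ a left line of height $u=\log\tau_0+4\log n$. Since $P$ is maximal at the start of $A$, this chain has $K_h=u-h$. By (L) it is crossed with probability at least $e^{-C\Delta}$. Lemma 2.1(ii) then shows that some vertex of line $i$ is joined to line $j$ with probability at least $e^{-C\Delta}$, under free boundary conditions. Translation in time and enlargement of the box give the claim. The same holds from line $j$.

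If $H\ge h+3g$, combine two such spans with a spine, using (5.1) and FKG. With probability at least $e^{-C\Delta}$, prescribed simultaneous vertices of the two end lines are joined within time $C\tau_0$. We call such a path an *arc*.

Next let $A$ be a barrier lying between falling slopes. By (L), it is crossed in time $\tau_0$ with probability at least $e^{-K_h(A)-C\Delta}$. Condition on the barrier and extend the crossing from its endpoints by spans. Repeating this over a block gives (B) with
$$
y=\max\big(h+3g,\ h+K_h(A)\big)+C\Delta.\tag{5.2}
$$

**Step 3: calibration.** Let $A$ be an inner slope, and let $W$ be its union with its two neighbors. In this step, call the parity of the neighbors open. Define
$$\rho=\tau^{-1}p^+(W^\circ,\log2\tau).$$
By Step 2, $|\log(1/\rho)-H(A)|\le C\Delta$. We show that this single rate serves, with much better precision, both when $A$ is a wire and when it is a barrier.

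A *lock* consists of a closed arc of $A$, together with two open spans of the neighbors. The spans start at the vertices diagonally adjacent to the ends of the arc. The three events concern disjoint boxes, so a lock has probability at least $e^{-C\Delta}$, uniformly. Hence every block contains a lock, except with probability $\varepsilon$.

Apply planar duality between two locks. Either their arcs are joined by a closed path, or an open path crosses $W^\circ$. Therefore, for the lifting in which $A$ is a wire, (W2) holds with $A^+=W$ and $y=\log(1/\rho)$. By (5.1), so does (W1), with $d=C\Delta$.

For the other role, wire the two sides of $W^\circ$ together. Let $X$ be the event that $W^\circ\times[0,2\tau]$ is crossed. Fix the bottom boundary condition. Let $r^+(t)$ and $r^-(t)$ be the probabilities of $X$ with a wired, respectively free, top at time $t$.

Consider an attempt at a lock in $[t-t_0,t]$, where $t_0=C\tau_0$. Let $E_1$ be the event that the closed arc exists, and $E_2$ the event that the two open spans exist. Then
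$$
r:=\phi^{\text{wired top}}(X\mid E_1)\le\phi^{\text{free top}}(X\mid E_2).
$$
Indeed, explore the highest arc in the first measure and the highest spans in the second. Together they form a curve. Below this curve, the measure that is free on the arc and wired on the spans dominates the first measure and is dominated by the second.

Both conditioning events have probability at least $s=e^{-C\Delta}$. Every conditional probability of $X$, given the strip $[t-t_0,t]$, lies between $r^-(t-t_0)$ and $r^+(t-t_0)$. Thus
$$
r^+(t)\le sr+(1-s)r^+(t-t_0),\qquad r^-(t)\ge sr+(1-s)r^-(t-t_0).
$$
The difference $r^+-r^-$ contracts by a factor $1-s$ at each attempt. Over a time $2\tau$ it falls below $\varepsilon$. The same argument applies at the bottom. So, with wired sides and with free top and bottom, $X$ has probability at least $\rho\tau-2\varepsilon$.

Now take any boundary condition on a box of 20 blocks over $W$. With probability at least $1/2$, both neighbors have spines over $[-2\tau,4\tau]$. Condition on the two outermost spines. By comparison of boundary conditions, they are joined with probability at least $q^{-1}(\rho\tau-2\varepsilon)$. The factor $q^{-1}$ pays for wiring them together. Adding spans of the two neighbors, by FKG, gives (B) with
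$$y=\log(1/\rho)+O(\log n).$$

We now adjust the heights so that every inner slope has height exactly $\log(1/\rho)$. It suffices to add at most $C\Delta$ to its first or second line.

**Step 4: accuracy of the adjusted system.** Fix $uJv$ and $w\in[\Gamma_{\ell'},\Gamma_{\ell'}^3]$, with $u,v\le2w$. For (U), declare the parity of the added lines open. For (L), declare it closed.

Take a skeleton of $P$ on $uJv$ at level $h$ that keeps each corner of Step 1 whose two slopes lie in $J$. All but a bounded number of its slopes are inner slopes of Step 1. The exceptions lie near the two ends or near $\mathcal B$. In those places $P$ consists of a bounded number of pieces without counter-moves of size $h$.

Take as wires the falling slopes of height at least $h+3g$. The intervals between them are the barriers. For (L), the two end intervals are barriers too. For (U), we discard them.

Use Step 3 for each piece that is an inner slope flanked by its two original neighbors. For the boundedly many other pieces, use (5.1) and (5.2), with $A^+=A$ for wires. Absorbing a short falling slope into a barrier, or raising a barrier to height $h+3g$, costs at most $3g$. So, end intervals aside, the numbers $y$ differ from the adjusted increments by at most $Cg+CN\log n\le C\Delta$ in total.

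For (U), the net fall of $P$ across a discarded end interval is at most $Cg$. Indeed each fall in it is smaller than $h+3g$, and is paired with an adjacent rise of size at least $h$. If there is no wire at all, the total fall is at most $h+Cg$, and (U) is trivial.

For (L), an end barrier has $y\le\max(h,r)+Cg$. Here $r$ is the largest rise in it that ends at the adjacent wire, or simply its largest rise if there is no wire. If $r\ge h$, the barrier represents an actual rise. If $r<h$, removing it and the adjacent wire from a subchain loses at most $Cg$. In either case $K_{w-\Delta_1}(\hat J)$ exceeds the corresponding quantity for the adjusted system by at most $C\Delta$.

Finally $\Delta_1\le C\Delta$. Also $w$ and $\sum y$ are at most polynomial in $\mu\ell$, so the terms in $\varepsilon$ are negligible. Lemma 3.1 shows that the adjusted system is $(\Gamma_{\ell'},C\Delta)$-accurate modulo $\mathcal B$.

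**Step 5: gluing.** Cut $I$ into pieces with $\lambda\ell'$ clean lines. On each piece, use the system constructed for the union of that piece and its neighbors. Overlapping systems vanish on $\mathcal B$. By uniqueness, they agree up to $C\Delta$ on clean intervals. So the glued system has error $C\Delta\le\Delta_{\ell'}/2$ on the required chains. The adjustments on such a chain add up to at most $CN\Delta\le\mu\ell^{1/3}$. ∎

### 5.2. The induction

Proposition 4.1 gives the probability bound for the finitely many scales $\ell_*\le\ell\le\ell_*^5$.

Suppose the bound holds up to scale $\ell$. Let $Q$ have that scale, with halves $Q'$ and $Q''$. By uniqueness when all three are good, and by the bound on $|S|$ otherwise,
$$
\|S(Q)-S(Q')-S(Q'')\|_2\le C\Delta_\ell.\tag{5.3}
$$
Hence $\|S\|_2/(\mu\sqrt\ell)$ changes by at most $C\ell^{-1/4}$ from one scale to the next. At scale $\ell_*$, Proposition 4.1, (4.2) and renewal theory show that its square is close to $\frac14\cdot\frac23=\frac16$. So the variance statement holds at every scale that the induction has reached.

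Now let $I$ be a window of scale $L>\ell_*^5$. Put $\ell_{30}=L$ and $\ell_{k-1}=2^{\lceil0.95\log_2\ell_k\rceil}$. Then $L^{0.21}\le\ell_0\le L^{0.22}$.

*The bad set.* Consider the windows of scale $\ell_0$ in $I$ that start at multiples of $\lambda\ell_0/2$. Seven disjoint ones are bad with probability at most $(2L\ell_0^{-40})^7\le L^{-45}$. Otherwise the bad ones are covered by a set $\mathcal B$ consisting of at most six intervals, with $|\mathcal B|\le18\lambda\ell_0$.

*The walks.* For $0\le k<30$, tile $I$ by windows $Q$ of scale $\ell_k$. Let $R_k$ be the walk whose steps are the $S(Q)$. Its steps are IID and symmetric, have variance of order $\mu^2\ell_k$, and are bounded by $\mu\ell_k^{1/2+2\eta}$.

Write $\ell'=\ell_{k+1}$. By the Berry–Esseen and Bernstein inequalities, outside an event of probability $L^2\exp(-L^{c})$ the following hold for every $k$.

- $R_k$ has a rise and a fall of size $6\Gamma_{\ell'}$ in every interval of $\lambda\ell'^{\,1-\eta}/20$ lines.
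- $R_k$ oscillates by at most $\Gamma_{\ell'}/20$ on every interval of $\lambda\ell'^{\,1-3\eta}$ lines.

We show that $I$ is good when none of these exceptional events occurs.

*The initial system.* On clean lines, use the witnesses of the tiles of scale $\ell_0$. On $\mathcal B$, put $x_i=0$. Uniqueness gives the weakened (G1) and (G2). Let $J$ have at most $\lambda\ell_0/8$ clean lines. There are two cases.

Suppose $J$ has a clean line and $|J|\le\lambda\ell_0/2$. Then it lies in a good window. That window's witness agrees with $x$ up to $C\Delta_{\ell_0}$ on clean intervals. On an interval of $k$ lines of $\mathcal B$, its increment is at most $Ck\log n+C\Delta_{\ell_0}$ in modulus. The penalty dominates this discrepancy if $C_1$ is large.

Otherwise at least three quarters of $J$ lies in $\mathcal B$. The clean parts contribute at most $C|J|\log n+C\Delta_{\ell_0}$ to $H(J)$. For $C_1$ large, the penalized bounds follow from Lemma 2.1(i).

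So Lemma 5.1 applies at scale $\ell_0$.

*Iteration.* Suppose the system at scale $\ell=\ell_k$ has been built, and every clean tile of that scale is good. Apply Lemma 5.1. By uniqueness and (G2), on a clean interval of at most $\lambda\ell'$ lines the new potential differs from $R_k$ by a function of oscillation at most
$$
\mu\ell^{1/3}+C(\ell'/\ell)\Delta_\ell+C\mu\ell^{1/2+2\eta}\le\Gamma_{\ell'}/100.
$$
So it satisfies (G1) and (G2) on clean intervals at scale $\ell'$. Clean tiles of scale $\ell'$ are therefore good, and the iteration continues.

At scale $L$, the total penalty is $C_1|\mathcal B|\log n\le C\mu L^{0.22}\le\Delta_L/2$. We absorb it into the error. There are at most seven clean components, and the potential is constant on $\mathcal B$. So the margins in the estimates on $R_{29}$ give (G1) and (G2) on all of $I$.

Thus $I$ is good with probability at least $1-L^{-40}$. This proves Theorem 2.3. ∎

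## 6. The correlation length: the proof of Theorem 1.2

We first take $\theta=0$. Place $[0,L]$ in a window of the smallest possible scale $\ell'$, and tile this window at scale $\ell=2^{\lceil0.95\log_2\ell'\rceil}$. With probability tending to one, the window and all its tiles are good. Write $\Gamma=\Gamma_{\ell'}$ and $\Delta=\Delta_{\ell'}$. Both are $o(\sqrt L)$.

By uniqueness and (G2), the potential $V$ of a witness is within $o(\sqrt L)$ of the walk with steps $S(Q)$. By (5.3), $\operatorname{Var}S(Q)/|Q|$ converges to a limit $\alpha^2>0$. The steps are $o(\sqrt L)$, so Donsker's theorem for triangular arrays gives
$$
V(L\,\cdot)/\sqrt L\Longrightarrow\alpha B.\tag{6.1}
$$
Theorem 2.3 gives $\alpha\sim\mu/\sqrt{6\lambda}$, which is the stated asymptotic value.

Let $H_*$ be the largest rise of $V$ on $[0,L]$, attained on an even chain $J_*$. We show that, with probability tending to one,
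$$
|\log\xi([0,L])-H_*|\le C\Delta.\tag{6.2}
$$
By (6.1), with probability tending to one $H_*\gg\Gamma$, and the largest fall inside $J_*$ is smaller than $H_*$ by much more than $\Delta$.

Apply (L) with $w=H_*+C\Delta$, for which the $K$ term vanishes. Every interval of duration $3e^w$ contains a crossing of $[0,L]$ with conditional probability at least $e^{-C\Delta}$. This gives the upper bound on $\xi$.

For the lower bound, let $T=e^{H_*-C\Delta}$. By (U), $J_*$ has a spine of duration $T$ with probability at least $1/2$. By (L) for $J_*^\circ$ and repeated attempts, it has a span in time $T/2$ with probability at least $1/2$. Glue overlapping spines by spans and use FKG. This gives $\xi(J_*)\ge cT$. Since $\xi$ increases with the chain, (6.2) follows, and with it the case $\theta=0$.

Taking $\delta=\theta/\sqrt L$ amounts to shifting $\omega_i$ by $(-1)^i\delta/\sigma$. Since $\nu\in C_c^\infty$, the function $\sqrt\nu$ is Lipschitz. So the location family is locally asymptotically normal [22, Ch. 7]. With $Y_i=-(-1)^i(\nu'/\nu)(\omega_i)$, the log-likelihood ratio on $[0,L]$ is
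$$
\frac\theta{\sigma\sqrt L}\sum_iY_i-\frac{\theta^2\,\mathbb EY_0^2}{2\sigma^2}+o_{\mathbb P}(1).
$$
The sums of the $Y_i$ converge jointly with (6.1). By (6.2) and Le Cam's third lemma [22, Ch. 6], the limit law is obtained by giving $\alpha B$ the drift $\beta\theta$, where
$$
\beta=\frac1\sigma\lim_{|Q|\to\infty}\frac{\operatorname{Cov}\big(S(Q),\sum_QY_i\big)}{|Q|}.
$$

It remains to see that this limit exists and is positive. Normalize the covariance at scale $\ell$ by $\mu\sqrt\lambda\,\ell$. By (5.3), it changes by at most $C\ell^{-1/4}$ per scale.

At scale $\ell_*$ we use Section 4. Since $\operatorname{Cov}\big((-1)^i\omega_i,Y_i\big)=1$, the rescaled sums of the $Y_i$ converge to the Brownian field plus an independent Brownian motion. By (4.2) and renewal theory, the normalized covariance is close to $\frac12\operatorname{Cov}(l,\zeta)=\frac13$ when $\ell_*$ is large. Hence $\beta>0$. ∎

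## 7. Smoothness of the free energy: the proof of Theorem 1.1

**Lemma 7.1.** *For arbitrary positive weights, and every chain $J\subset[i+1,j-1]$,*
$$
\big|f[i,j]-f[i+1,j]-f[i,j-1]+f[i+1,j-1]\big|\le1/\xi(J).
$$

*Proof.* Call open the paths that can cross $J$. Work in $[i,j]\times[0,T]$, with top and bottom free for open paths.

Give $a_i$ two positive values $a_i^\pm$, with $a_i^+$ the more favorable to open paths. Do the same for $a_j$. Denote the four partition functions and measures by $Z^{\pm\pm}$ and $\phi^{\pm\pm}$. The function
$$\Psi=(a_i^+/a_i^-)^{\#\text{marks on line }i}$$
is increasing, and
$$
\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}}=\frac{\phi^{-+}(\Psi)}{\phi^{--}(\Psi)}\ge1.
$$

Explore the rightmost spine of $J$. To its left the boundary condition is free for open paths. Therefore
$$
\phi^{-+}(\Psi)\,\phi^{++}(\text{spine})=\phi^{-+}(\Psi;\text{spine})\le\phi^{--}(\Psi).
$$
Moreover $\phi^{++}(\text{spine})\ge e^{-T/\xi(J)+o(T)}$, uniformly in the weights outside $J$. Let one value of each weight tend to zero, take logarithms, and let $T\to\infty$. ∎

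Put $A_L(\delta)=\mathbb Ef[1,L]+\mathbb Ef[2,L+1]$ and $U_L=A_L-2A_{L-1}+A_{L-2}$. The law of the weights has period two, so $U_L$ is a sum of two expectations of the differences in Lemma 7.1.

Fix a compact set of values of $\delta$. For each $\delta$, there is one parity for which $\xi(J)$ is at least its value at $\delta=0$, by monotonicity. By Theorem 1.2 and self-duality, a chain of this parity with $m$ lines has $\xi\ge e^{c\sqrt m}$ with probability at least $1/2$, for large $m$. We also have $1/\xi\le C$ always, where constants may now depend on $q$, $\sigma$ and the compact set.

Use about $L/(2m)$ disjoint such chains, with $m\approx L^{2/3}$. Lemma 7.1 gives
$$
|U_L(\delta)|\le Ce^{-c\sqrt m}+C2^{-L/(2m)}\le Ce^{-cL^{1/3}}.\tag{7.1}
$$
Consequently
$$2F=A_2-A_1+\sum_{L\ge3}U_L.$$

Now move $\delta$ from the weights into the density of the disorder. Then $A_L$ is the integral of a function of size $O(L)$, independent of $\delta$, against a product of $L+1$ translates of $\nu$. All derivatives of $\nu$ are integrable. Hence $A_L$ is smooth, and $|U_L^{(k)}|\le C_kL^{k+1}$.

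Combine this bound at order $2k$ with (7.1), through the Landau–Kolmogorov interpolation inequality. We obtain
$$
|U_L^{(k)}|\le C_kL^{k+1}e^{-cL^{1/3}/2}.
$$
Every differentiated series therefore converges locally uniformly, and $F\in C^\infty(\mathbb R)$. ∎

## Appendix A. Independent percolation

Consider a chain $J$ of $N$ lines in continuous time. The marks on line $k$ form independent Poisson processes with rates $e^{-y_k}$, where $y_k\ge0$. We use the $y_k$ as heights.

**Lemma A.1.** *Let $\Delta=C\big(N+\log(2+\sum y_k)\big)$ and $w\ge\Delta$. The probability of a crossing within time $e^w$ lies between $\exp(-K_{w-\Delta}(J)-\Delta)$ and $\exp(w-H(J)+\Delta)$.*

*Proof.* Let $s(T)$ be the probability of a spine of duration $T$, and let $R$ be its exponential decay rate. Then
$$
e^{-RT}\le s(T)\le N^2e^{-RT}.\tag{A.1}
$$
The first inequality is submultiplicativity. For the second, let $c_{kl}(T)$ be the probability that $(k,0)$ is joined to $(l,T)$ in the infinite strip. By FKG and reflection, $c_{kl}(T)^2\le c_{kk}(2T)$. Since $c_{kk}$ is supermultiplicative, $c_{kk}(2T)\le e^{-2RT}$.

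We use the exact solution of the open transverse field Ising chain [17]. With fields $h_k$ and couplings $J_k$, its spin correlations decay in imaginary time at twice the smallest singular value of the bidiagonal matrix with diagonal $(h_k)$ and superdiagonal $(J_k)$.

These correlations are connection probabilities of the continuum random-cluster model with $q=2$ [1]. By finite energy, our percolation lies between two such models, whose rates differ from ours by bounded factors. The entries of the inverse bidiagonal matrix are alternating products of the rates. Therefore
$$
\Big|\log(1/R)-\max_{J'}H(J')\Big|\le CN,\tag{A.2}
$$
where $J'$ ranges over subchains with the parity of $J$. Since $1-s(T)\le RT$, the upper bound follows.

For the lower bound, let $w'=w-\Delta$ and $K=K_{w'}(J)$. Orient the potential so that it rises across lines with the parity of $J$. Run its increments through a process started at $0$ and clipped to $[0,w']$.

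The total overflow at $w'$ is at most $K$. Indeed, between a visit to $0$ and the last overflow before the next visit, the potential rises by $w'$ plus the overflow. Whenever the process is clipped at $0$, reduce the height of that line by the clipped amount. This only makes crossings less likely. The modified potential is the clipped process plus the accumulated overflow. So its falls are at most $w'$, and its rises are at most $w'+K$.

Let $R$ and $s$ now refer to the modified chain, and let $R^\circ$ and $s^\circ$ refer to its interior. By (A.2),
$$R\ge e^{-w'-K-CN},\qquad R^\circ\ge e^{-w'-CN}.$$
Put $T=e^w/2$. Any crossing either lies in some interval $[kT,(k+2)T]$, or contains a spine of $J^\circ$ over some $[kT,(k+1)T]$. By FKG,
$$e^{-RT}\ge s(2T)\big(1-s^\circ(T)\big).$$
Together with (A.1), this gives
$$
1-s(2T)\ge\tfrac12\min(1,RT)-N^2e^{-R^\circ T}\ge\tfrac14e^{-K},
$$
by the choice of $\Delta$. ∎
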